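\documentclass{amsart}

\usepackage{latexsym}
\usepackage{amssymb}

\newtheorem{THM}{Theorem}
\newtheorem{Lemma}[THM]{Lemma}
\newtheorem{Cor}[THM]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ol}{\overline}
\newcommand{\kk}{\langle k\rangle}
\renewcommand{\phi}{\varphi}

\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Positive harmonic functions and bounded curvature]{Positive harmonic functions on embedded minimal surfaces of bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a connected, properly embedded minimal surface in $\R^3$ which has bounded Gauss curvature and carries non-constant positive harmonic functions. Thus the Liouville conjecture of Meeks and Sullivan fails even for surfaces of bounded curvature, on which bounded harmonic functions are known to be constant. The surface is a stack of planes joined by infinitely many chains of catenoidal necks, all of nearly the same size, which follow skew lines.
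\end{abstract}

\maketitle

\section{Introduction}

A connected surface has the \emph{strong Liouville property} if its positive harmonic functions are constant, and the \emph{weak Liouville property} if its bounded harmonic functions are constant. By the halfspace theorem of Hoffman and Meeks~\cite{HM}, an affine function that is positive on a connected, properly immersed minimal surface in $\R^3$ is constant on it. A question of Sullivan, now known as the Liouville conjecture of Meeks and Sullivan, asks whether every connected, properly embedded minimal surface has the strong Liouville property (see~\cite{CKMR,MP}). By coupling Brownian motions, Neel~\cite{Neel} proved the weak property for all such surfaces of bounded curvature, leaving the strong property open for this class. In this paper, we settle the bounded curvature case in the negative. We construct a properly embedded minimal surface with bounded curvature and one end which has infinitely many linearly independent positive harmonic functions.

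Bounded curvature is a severe restriction. Meeks and Rosenberg~\cite{MR} show that it gives a properly embedded minimal surface a tubular neighborhood of fixed radius, and hence at most cubic area growth. A construction therefore cannot use smaller and smaller necks, as in~\cite{TrUnb}, or sheets that crowd together. Among related results, the strong Liouville property holds for triply periodic surfaces, and for surfaces with two limit ends, which Collin, Kusner, Meeks, and Rosenberg~\cite{CKMR} prove to be recurrent. The same paper gives an immersed example without the weak property. Meeks, P\'erez, and Ros~\cite{MPR} prove further Liouville theorems for periodic surfaces, and Colding and Minicozzi~\cite{CM} prove one for slowly growing functions on minimal disks of quadratic area growth.

The idea of joining parallel planes by small necks and balancing the forces between the necks is due to Traizet~\cite{TrRiem}. Morabito and Traizet~\cite{MT} treat non-periodic stacks with a bounded number of necks between consecutive planes, and periodic configurations related to the Toda lattice appear in~\cite{GLWY}. We need infinitely many necks between consecutive planes. We arrange them in chains, each close to a rotated copy of one fixed Riemann minimal example. The chains move apart linearly, so the force on each is summable along its length and only deflects it slightly. Our Weierstrass data come from a contraction argument like that of~\cite{TrNodes}, applied to spinors (see~\cite{KS}) rather than to $1$-forms.

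The chains cross each plane in a sparse sequence of crowded rings. The sparseness gives a slowly growing subharmonic function supported in a single plane. The crowding makes the Green's function of the surface very small on the rings, so that this function can be made harmonic by adding a potential.

\section{A description of the gluing}

We identify $\R^3$ with $\C\times\R$, give $\C^2$ the maximum norm, and write $\one=(1,1)$ and $\kk=1+|k|$. The necks will have size about $t$, which we take smaller than finitely many absolute constants, and we set $L=4\log(1/t)$. Constants written $C$ or implicit in $O(\cdot)$ are absolute. Those written $C_t$ or implicit in $O_t(\cdot)$ depend only on $t$.

Take copies of $\C$ indexed by $k\in\Z$, called \emph{sheets}, and a set $J\subset\{2,3,\ldots\}$. For $j\in J$, the neck $(j,k)$ will join sheet $k$ to sheet $k+1$. The necks with a given $j$ form a \emph{column}. The data for the gluing are unit complex numbers $\alpha_j$, points $q_{j,k}\in\C$, and parameters $x_{j,k}=(y_{j,k},\sigma_{j,k})\in\C^2$ with $|x_{j,k}-\one|\leq 1/10$. We assume that
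\begin{equation}\label{Eqn:Sep}
\sum_{i\neq j}|q_{i,k}-q_{j,k}|^{-1}\leq w_{j,k}:=j^{-8}\kk^{-4/5},
\end{equation}
and that, for each $k$, we have $\re q_{j,k}\geq |q_{j,k}|/2\geq j^4$ for all but finitely many $j$. The first assumption keeps the columns at least $256$ apart and gives $\sum_j(1+|z-q_{j,k}|)^{-1}\leq 2$ for all $z$. The second gives, by dominated convergence,
\begin{equation}\label{Eqn:Ray}
\sum_j|z-q_{j,k}|^{-1}=o(|z|^{-1/2})\quad\text{as $z\to-\infty$ along the real axis.}
\end{equation}

Let $a_{j,k}=\alpha_j\sigma_{j,k}\ol{\sigma}_{j,k-1}/\ol{y}_{j,k}$, so that $0.7<|a_{j,k}|<1.4$. The neck $(j,k)$ has a \emph{lower mouth} at the point $q_{j,k}+a_{j,k}$ of sheet $k$ and an \emph{upper mouth} at the point $q_{j,k+1}$ of sheet $k+1$. If $p$ is one of these, then $p'$ denotes the other. We set $\tau_p=t\sigma_{j,k}$ at the lower mouth and $\tau_p=-t\ol{\sigma}_{j,k}$ at the upper mouth. Let $\Omega_k$ be sheet $k$ with the open disks $D(p,|\tau_p|)$ removed. Gluing boundary circles by the anti-conformal transition maps
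\[
p+\zeta\sim p'+\zeta',\qquad \zeta'=\ol{\tau_p^2/\zeta},
\]
gives a connected surface $\Sigma$ with a conformal structure. On the circles, these maps are rotations.

For $(A,B)\in\C^2$, let $(A,B)^*=(\ol B,-\ol A)$. We want holomorphic functions $\Psi=(A,B)$, defined near each $\Omega_k$, such that near each boundary circle
\begin{equation}\label{Eqn:Spin}
\Psi(p+\zeta)=\frac{\tau_p}{\zeta}\,\Psi(p'+\zeta')^* .
\end{equation}
Since $d\zeta'/\zeta'=-\ol{d\zeta/\zeta}$, this relation matches the forms $A^2dz$, $B^2dz$, and $AB\,dz$ at $p'$ with $-\ol{B^2dz}$, $-\ol{A^2dz}$, and $\ol{AB\,dz}$ at $p$. Hence
\begin{equation}\label{Eqn:Res}
\res_pA^2=\ol{\res_{p'}B^2},\qquad \res_{p'}AB=-\ol{\res_pAB},
\end{equation}
where $\res_p$ is the coefficient of $1/\zeta$ in the Laurent series about $p$. Also,
\[
\omega=\left(A^2dz-\ol{B^2dz},\ 2\re(AB\,dz)\right)
\]
is a well-defined harmonic $1$-form on $\Sigma$. If $\Psi$ has no zeroes, any primitive of $\omega$ is a conformal minimal immersion, with metric and curvature
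\begin{equation}\label{Eqn:Curv}
(|A|^2+|B|^2)^2|dz|^2,\qquad K=-\frac{4|A\,\partial_zB-B\,\partial_zA|^2}{(|A|^2+|B|^2)^4}.
\end{equation}

To find $\Psi$, consider uniformly bounded families $\Phi=(\Phi_p)$ of holomorphic maps $D(0,1/4)\to\C^2$, one for each mouth, with the supremum norm. Put
\[
S_p(\zeta)=\frac{\tau_p}{\zeta}\,\Phi_{p'}\Big(\ol{\tau_p^2/\zeta}\Big)^*,
\qquad
(T\Phi)_p(\zeta)=\sum_{\tilde p\neq p}S_{\tilde p}(p+\zeta-\tilde p),
\]
where sums over mouths always run over a single sheet. The function $S_p$ is holomorphic for $|\zeta|>4|\tau_p|^2$, and $|S_p(\zeta)|\leq |\tau_p|\,\|\Phi\|/|\zeta|$. By~\eqref{Eqn:Sep}, the real-linear operator $T$ has norm at most $Ct$. We let
\[
\Phi=\sum_{n\geq0}T^n(1,0)\qquad\text{and}\qquad \Psi(z)=(1,0)+\sum_pS_p(z-p).
\]
Then $\Psi(p+\zeta)=\Phi_p(\zeta)+S_p(\zeta)$. The operation on the right of~\eqref{Eqn:Spin} takes $\Phi_{p'}$ to $S_p$ by definition. It takes $S_{p'}$ to $\Phi_p$ because $\ol{\tau}_{p'}=-\tau_p$ and $\Phi_p^{**}=-\Phi_p$. So~\eqref{Eqn:Spin} holds. We have $\Psi=(1,0)+O(t)$ at distance at least $1/4$ from the mouths, and
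\begin{equation}\label{Eqn:Near}
\Psi(p+\zeta)=(1,-\tau_p/\zeta)+O(t)\qquad\text{for }|\tau_p|/2\leq|\zeta|\leq1/4 .
\end{equation}
In particular, $A=1+O(t)$ and, by Cauchy's estimate, $|\partial_z\Psi|\leq C/t$ on $\Omega_k$. Thus the metric~\eqref{Eqn:Curv} is non-degenerate, and $|K|\leq C/t^2$ for every choice of data.

We turn to the periods of $\omega$. For $Q=A^2$, $B^2$, or $AB$, write the negative part of the Laurent series of $Q$ about $p$ as $(\res_pQ)/\zeta+\partial_\zeta[Q]_p$, where $[Q]_p$ vanishes at infinity. Cauchy integrals over $|\zeta|=1/8$ give $\res_pQ=O(t)$, and $[Q]_p=O(t/|\zeta|)$ for $|\zeta|\geq1/4$. On each sheet, $A^2-1$, $B^2$, and $AB$ equal the sums of their negative parts. Indeed, the differences are bounded entire functions, and they tend to zero along the negative axis by~\eqref{Eqn:Ray}. Define
\[
Y_p(\zeta)=\left([A^2]_p-\ol{[B^2]_p},\ 2\re[AB]_p\right)+2\left(-\ol{\res_pB^2},\ \re\res_pAB\right)\log|\zeta| .
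\]
The form $\vartheta_k=(dz,0)+\sum_pdY_p(z-p)$ is exact on $\Omega_k$. It equals $\omega$ if, at every mouth, $\res_pAB$ is real and $\res_pA^2=-\ol{\res_pB^2}$.

For a function $\psi$ on sheet $k$, let $\psi[j]$ be its mean over the circle $\partial D(q_{j,k},3)$, and let $\psi[p]$ be its mean over $\partial D(p,|\tau_p|)$. Let $X_k$ be any primitive of $\vartheta_k$. Let $p$ be the lower mouth of the neck $(j,k)$, and let $\tilde p=q_{j,k}$ be the other mouth of column $j$ in sheet $k$. We define complex numbers $f_{j,k}$, $c_{j,k}$, $E_{j,k}$, $b_{j,k}$ and real numbers $G_{j,k}$ by
\begin{gather*}
\res_pB^2=-2t^2\,\ol{\alpha_jf_{j,k}},\qquad \res_pAB=-t\,c_{j,k},\\
\res_pB^2+\res_{\tilde p}B^2=-2t^2\,\ol{\alpha_jE_{j,k}},\\
(\alpha_jb_{j,k},\,tG_{j,k})=\left(X_k[p]-X_k[j]\right)-\left(X_{k+1}[p']-X_{k+1}[j]\right).
\end{gather*}
These do not depend on the primitives. One can think of $f$ and $c$ as the horizontal and vertical flux of a neck, of $E$ as the force on a column, and of $(b,G)$ as the displacement along a column. Suppose that, for all $j$ and $k$,
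\begin{gather}
c_{j,k}\in\R,\qquad f_{j,k}-f_{j,k-1}=E_{j,k},\label{Eqn:C1}\\
X_{k+1}[j]-X_k[j]=(\alpha_jb_{j,k},\,tG_{j,k}).\label{Eqn:C2}
\end{gather}
The second equation in~\eqref{Eqn:C1} says that $\res_pB^2+\res_{p'}B^2=0$ at every neck, so~\eqref{Eqn:Res} gives $\vartheta_k=\omega$. Equation~\eqref{Eqn:C2} says that $X_k[p]=X_{k+1}[p']$. Thus, under~\eqref{Eqn:C1} and~\eqref{Eqn:C2}, the $X_k$ fit together to give a minimal immersion $X:\Sigma\to\R^3$.

We first compute these quantities for a single column, dropping the index $j$. For bounded sequences indexed by $\Z$, we use the localized norms $\|u\|_{(k)}=\sup_l2^{-|l-k|}|u_l|$.

\begin{Lemma}\label{Lem:One}
To each sequence $u$ in $\C^2$ with $\sup_k|u_k-\one|\leq1/20$ we can assign parameters $x(u)=u+O(t)$ for which a single column has
\[
(f_k,c_k)=u_k,\qquad b_k=b^0_k(u),\qquad G_k=L\re c_k+R_k(u).
\]
The maps $b^0$ and $R$ commute with the shift in $k$ and do not depend on $\alpha$ or $q$. Further, $b^0_k(\one)=1+O(t)$, $|R_k|\leq C$, and
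\[
|b^0_k(u)-b^0_k(\tilde u)|+|R_k(u)-R_k(\tilde u)|\leq C\|u-\tilde u\|_{(k)} .
\]
\end{Lemma}

\emph{Proof:} Changing $q$ only translates the sheets. Passing from direction $1$ to direction $\alpha$ rotates the sheets and multiplies $B$ by $\ol\alpha$. Neither operation changes $f$, $c$, $b$, or $G$.

Say that a quantity with index $k$ is $O^*(s)$ if it is bounded by $Cs$ and is $Cs$-Lipschitz in $x$ for the norm $\|\cdot\|_{(k)}$. At a mouth in sheet $k$, the term $T^n(1,0)$ depends only on the $x_l$ with $|l-k|\leq n$. Its size, and its Lipschitz constant in these variables, are at most $(Ct)^n$. So on the circles of radius $1/8$ about the two mouths,
\[
\Psi(z)=\left(1,\ \frac{t\ol\sigma_{k-1}}{z-q_k}-\frac{t\sigma_k}{z-q_k-a_k}\right)+O^*(t^2).
\]
Taking residues gives $(f_k,c_k)=x_k+O^*(t)$. The mean of $Y_p(z-p)$ over a circle of radius $s$ enclosing $D(p,|\tau_p|)$ is $2(-\ol{\res_pB^2},\re\res_pAB)\log s$. Its mean over the boundary circle at the other mouth of the same sheet is its value at that mouth, which is $O^*(t)$ by the Cauchy integrals. Hence $b_k=\ol\alpha a_k+O^*(t)$ and $G_k=L\re c_k+O^*(1)$.

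Since $2^{-|l-k|}\|\cdot\|_{(l)}\leq\|\cdot\|_{(k)}$, the map $x\mapsto(f,c)-x$ is $Ct$-Lipschitz in each norm $\|\cdot\|_{(k)}$, as well as in the supremum norm. The contraction principle gives a unique solution $x(u)$ of $(f,c)=u$, and $x(u)$ is $2$-Lipschitz in each of these norms. The lemma follows. $\Box$

On a constant sequence with value $(f,c)$, the number $R_k$ does not depend on $k$, and we call it $R(f,c)$. Let $v=b^0_k(\one)=1+O(t)$ and $g=L+R(1,1)$. For $|f-1|\leq1/20$, the map $c\mapsto1-(R(f,c)-R(1,1))/L$ is a contraction of $[19/20,21/20]$, because $L$ is large. Its fixed point $\gamma(f)$ satisfies
\begin{equation}\label{Eqn:Gamma}
L\gamma(f)+R(f,\gamma(f))=g,\qquad\gamma(1)=1,\qquad|\gamma(f)-\gamma(\tilde f)|\leq|f-\tilde f| .
\end{equation}

Next we estimate the interaction between columns.

\begin{Lemma}\label{Lem:Many}
Suppose each column $j$ has parameters $x(u_j)$, where $u_j=(u_{j,k})_{k\in\Z}$. Then, up to errors $O_t(w_{j,k})$,
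\[
(f_{j,k},c_{j,k})=u_{j,k},\qquad b_{j,k}=b^0_k(u_j),\qquad G_{j,k}=L\re c_{j,k}+R_k(u_j).
\]
Moreover, with $M_k=\sup_i(|c_{i,k}-\ol c_{i,k-1}|+w_{i,k})$,
\begin{equation}\label{Eqn:Force}
|E_{j,k}|\leq C_t\,w_{j,k}\left(w_{j,k}+M_k^2\right)\qquad\text{and}\qquad\sum_j\alpha_jE_{j,k}=0 .
\end{equation}
\end{Lemma}

\emph{Proof:} Write $T=T_0+T_1$, where $T_0$ contains the terms in which $p$ and $\tilde p$ belong to the same column. Let $\Phi^0$ be the family obtained by treating each column alone. Then $(I-T_0)(\Phi-\Phi^0)=T_1\Phi$, and the right side is $O(w_{j,k})$ at the mouths of column $j$ in sheet $k$. On each column, $T_0$ has norm at most $Ct$ for $\|\cdot\|_{(k)}$, and $\|w_j\|_{(k)}=w_{j,k}$. So $\Phi-\Phi^0=O(w_{j,k})$ at these mouths, and their residues and their contributions to $(b,G)$ change by $O_t(w_{j,k})$. The other columns contribute $O(w_{j,k})$ to $\vartheta_k$ on $D(q_{j,k},3)$. This proves the first claim.

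Now fix $k$ and drop it from the notation. The two terms of $B$ coming from column $i$ have sum $B_i(z)=\beta_i/(z-q_i)+O(|z-q_i|^{-2})$ for $|z-q_i|\geq3$, for some constant $\beta_i$. Integrating $AB$ over $\partial D(q_i,3)$ gives $t(\ol c_{i,k-1}-c_{i,k})=\beta_i+O(w_i)$, and so $|\beta_i|\leq CM_k$. On $D(q_j,3)$, the function $B-B_j$ is holomorphic and equals $\sum_{i\neq j}\beta_i/(q_j-q_i)+O(w_j^2)$. Only the cross term $2B_j(B-B_j)$ contributes to the integral of $B^2$ over the boundary of this disk, and the bound on $E_{j,k}$ follows. Finally, as $z\to-\infty$,
\[
B^2(z)=\sum_j\left(\frac{-2t^2\,\ol{\alpha_jE_j}}{z-q_j}+O(|z-q_j|^{-2})\right).
\]
We multiply by $z$ and use~\eqref{Eqn:Ray} and dominated convergence to get $\sum_j\alpha_jE_j=0$. $\Box$

\section{The gluing along skew lines}

From now on $t$ is fixed, and $n_0$ is a large integer. In this section, $o(1)$ denotes a quantity that tends to zero as $n_0\to\infty$, uniformly in all other variables. For $n\geq n_0$, let
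\[
J_n=\{j:2^{n^2}\leq j<2^{(n+1)^2}\},\qquad N_n=|J_n|\geq2^{n^2},\qquad\rho_n=2^{80(n+1)^2},
\]
and let $J=\bigcup_{n\geq n_0}J_n$. Let the points $P_j$, $j\in J_n$, be equally spaced on the circle $\partial D(10\rho_n,\rho_n)$, which we call the $n$th \emph{ring}. Their spacing is at least $4\rho_n/N_n$. Thus $|P_i-P_j|\geq j^{79}$ for all $i<j$ in $J$. Also, $\log|P_j|\leq C\log j$.

We choose the $\alpha_j$ inductively so that, for every $i<j$, we have $|\alpha_j-\alpha_i|\geq i^{-2}$ and the angle between the real lines spanned by $v(\alpha_j-\alpha_i)$ and $P_j-P_i$ has sine at least $i^{-2}$. This is possible because the chord from $\alpha_i$ to $\alpha_j$ turns at half the speed of $\alpha_j$. Each $i$ therefore excludes a subset of the unit circle of length at most $Ci^{-2}$, and these lengths sum to $o(1)$. For $i<j$ and all $k$, we get
\[
|P_j-P_i+kv(\alpha_j-\alpha_i)|\geq i^{-2}\max\left(|P_j-P_i|,\,|kv(\alpha_j-\alpha_i)|\right)\geq\tfrac14\left(j^{77}+i^{-4}|k|\right).
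\]
We will only use points $q_{j,k}$ satisfying
\begin{equation}\label{Eqn:Pos}
|q_{j,k}-P_j-kv\alpha_j|\leq j^{-5}|k|+j^7 .
\end{equation}
For such points and $i<j$, we have $|q_{i,k}-q_{j,k}|\geq\frac18(j^{77}+j^{-4}|k|)\geq j^{12}\kk^{4/5}$. Hence both assumptions of the previous section hold.

For a sequence $\psi=(\psi_k)$ in $H^1_{\rm loc}(\C)$, let $D\psi_{j,k}=\psi_{k+1}[j]-\psi_k[j]$ and
\[
\cE(\psi)=\frac1{4\pi}\sum_k\int_\C|\nabla\psi_k|^2+\frac1L\sum_{j,k}(D\psi_{j,k})^2 .
\]
We say that $\psi$ has compact support if each $\psi_k$ does and only finitely many are non-zero. The next lemma will be used both to close the periods and to bound the Green's function. Its proof uses the following standard fact. If two circles of radius at least $s$ lie in a closed disk $\mathcal B$ of radius $S\geq2s$, then the means of a function $\chi$ over them differ by at most
\begin{equation}\label{Eqn:Log}
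C\left(\log(S/s)\int_{\mathcal B}|\nabla\chi|^2\right)^{1/2}.
\end{equation}

\begin{Lemma}\label{Lem:Cap}
Assume~\eqref{Eqn:Pos}. If $\psi$ has compact support and $\cE(\psi)\leq1$, then
\[
\Big|\frac1{N_n}\sum_{j\in J_n}\psi_k[j]\Big|\leq C_t\kk^{1/2}2^{-n^2/5}\qquad\text{and}\qquad|\psi_k[j]|\leq C_t(\kk\log j)^{1/2}.
\]
\end{Lemma}

\emph{Proof:} Let $I(n,k)$ be the average on the left. The Cauchy--Schwarz inequality gives $|I(n,k)-I(n,0)|\leq(L|k|/N_n)^{1/2}$. There is an integer $l$ with $0\leq l\leq2^{n^2/2}$ and $\int|\nabla\psi_l|^2\leq4\pi2^{-n^2/2}$. In sheet $l$, the circles belonging to $J_n\cup J_{n+1}$ lie in $D(0,12\rho_{n+1})$, so~\eqref{Eqn:Log} gives $|I(n,l)-I(n+1,l)|\leq Cn2^{-n^2/4}$. Passing from sheet $0$ to sheet $l$ and back, we find that
\[
|I(n,0)-I(n+1,0)|\leq C_t\,n\,2^{-n^2/4}.
\]
Since $I(n,0)=0$ for large $n$, the first estimate follows by summation. For the second, let $j\in J_n$. Then $|\psi_0[j]-I(n,0)|\leq Cn\leq C(\log j)^{1/2}$ by~\eqref{Eqn:Log}, and $|\psi_k[j]-\psi_0[j]|\leq(L|k|)^{1/2}$. $\Box$

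\begin{Lemma}\label{Lem:Periods}
If $n_0$ is large, there are data satisfying~\eqref{Eqn:Pos}, with $x_{j,k}=\one+O(t)$, and primitives $X_k$ for which~\eqref{Eqn:C1} and~\eqref{Eqn:C2} hold.
\end{Lemma}

\emph{Proof:} Let $\cK$ be the set of arrays $(q_{j,k},F_{j,k},\eta_{j,k},\epsilon_{j,k})\in\C\times\C\times\R\times\C^2$ satisfying~\eqref{Eqn:Pos} and
\[
F_{j,0}=1,\qquad\sum_k\kk^{1/2}|F_{j,k}-F_{j,k-1}|\leq j^{-6},\qquad\|\eta\|_2\leq t,\qquad|\epsilon_{j,k}|\leq jw_{j,k},
\]
where $\|\cdot\|_2$ is the norm of $\ell^2(J\times\Z)$. This set is non-empty, convex, and compact in the product topology. Given a point of $\cK$, we put
\[
u_{j,k}=\left(F_{j,k},\,\gamma(F_{j,k})+\eta_{j,k}\right)+\epsilon_{j,k}=\one+O(t)
\]
and perform the gluing with parameters $x(u_j)$. We will rewrite~\eqref{Eqn:C1} and~\eqref{Eqn:C2} as a fixed point problem on $\cK$.

We first choose the primitives. Let $\lambda_{j,k}(z)=\log\max(|z-q_{j,k}|,3)$, so that $\Delta\lambda_{j,k}=2\pi\mu_{j,k}$, where $\mu_{j,k}$ is the uniform probability measure on $\partial D(q_{j,k},3)$. Let $m_{j,k}=\re(c_{j,k-1}-c_{j,k})$. The sum of $Y_p(z-p)$ over the two mouths of column $j$ in sheet $k$ has the form
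\[
\left(4t^2\alpha_jE_{j,k},\,2tm_{j,k}\right)\lambda_{j,k}+Z_{j,k}.
\]
Here $Z_{j,k}[j]=0$, and $Z_{j,k}=O(t/(1+|z-q_{j,k}|))$ at distance at least $1/4$ from the mouths. Write $\sum_jZ_{j,k}=(Z_k,tH_k)$. Then $Z_k=O(t)$ and $H_k=O(1)$ at distance at least $1/4$ from the mouths, while $Z_k[j]$ and $H_k[j]$ are $O(w_{j,k})$. For the horizontal part of $X_k$ we take
\[
W_k=z+Z_k+4t^2\sum_j\alpha_jE_{j,k}\lambda_{j,k}.
\]
By~\eqref{Eqn:Force}, we may replace $\lambda_{j,k}$ in the last sum by $\lambda_{j,k}-\log(3+|z|)$. So that sum is at most $C_t\sum_jw_{j,k}\log(j\kk)=o(1)$ in absolute value. In particular, $s_{j,k}:=W_k[j]-q_{j,k}$ is $o(1)$.

For the vertical part of $X_k$ we will take $h_k=t(gk+\phi_k+H_k)$, where $\phi_k$ has finite Dirichlet integral and
\begin{equation}\label{Eqn:Poisson}
\Delta\phi_k=4\pi\sum_jm_{j,k}\mu_{j,k}.
\end{equation}
Any such $\phi_k$ satisfies
\begin{equation}\label{Eqn:Grad}
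\nabla\phi_k=2\sum_jm_{j,k}\nabla\lambda_{j,k}.
\end{equation}
Indeed, the difference of the two sides is harmonic. By the mean value property on unit disks and~\eqref{Eqn:Ray}, it is bounded and tends to zero along the negative axis. Thus $(W_k,h_k)$ is a primitive of $\vartheta_k$. If we set $r=G-g-L\eta-DH$, then~\eqref{Eqn:C2} becomes
\begin{equation}\label{Eqn:C3}
(q+s)_{j,k+1}-(q+s)_{j,k}=\alpha_jb_{j,k},\qquad D\phi=L\eta+r .
\end{equation}

We now define new arrays $\hat\epsilon$, $\hat F$, and $\hat q$ by
\begin{gather*}
\hat\epsilon_{j,k}=u_{j,k}-(f_{j,k},c_{j,k}),\qquad\hat F_{j,0}=1,\qquad\hat F_{j,k}-\hat F_{j,k-1}=E_{j,k},\\
(\hat q+s)_{j,0}=P_j,\qquad(\hat q+s)_{j,k+1}-(\hat q+s)_{j,k}=\alpha_jb_{j,k},
\end{gather*}
and check that they obey the bounds defining $\cK$ when $n_0$ is large. By Lemma~\ref{Lem:Many}, $|\hat\epsilon_{j,k}|\leq C_tw_{j,k}\leq jw_{j,k}$. The same lemma gives
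\[
|c_{j,k}-\ol c_{j,k-1}|\leq|F_{j,k}-F_{j,k-1}|+|\eta_{j,k}|+|\eta_{j,k-1}|+C_tjw_{j,k}.
\]
The right side is square summable over $J\times\Z$, and so $\sum_kM_k^2\leq C_t$. Then~\eqref{Eqn:Force} yields
\[
\sum_k\kk^{1/2}|E_{j,k}|\leq C_tj^{-8}\sum_k\left(\kk^{-11/10}+M_k^2\right)\leq j^{-6},
\]
which is the bound for $\hat F$. Next, Lemmas~\ref{Lem:One} and~\ref{Lem:Many} give $|b_{j,k}-v|\leq C_tj^{-6}+C\|\eta_j\|_{(k)}$, and $\sum_{j,k}\|\eta_j\|_{(k)}^2\leq2t^2$. Therefore
\[
|\hat q_{j,k}-P_j-kv\alpha_j|\leq1+C_tj^{-6}|k|+C|k|^{1/2}\leq C_t\left(j^{-6}|k|+j^6\right),
\]
and $\hat q$ satisfies~\eqref{Eqn:Pos}.

It remains to define $\hat\eta$. By Lemma~\ref{Lem:Many} and~\eqref{Eqn:Gamma},
\[
r_{j,k}=R_k(u_j)-R\left(F_{j,k},\gamma(F_{j,k})\right)+O_t(jw_{j,k}).
\]
So Lemma~\ref{Lem:One} gives
\[
|r_{j,k}|\leq C\|\eta_j\|_{(k)}+C\sup_l2^{-|l|}|F_{j,k+l}-F_{j,k}|+C_tjw_{j,k}.
\]
Since $\sum_k|F_{j,k+l}-F_{j,k}|^2\leq l^2j^{-12}$, it follows that $\|r\|_2\leq Ct+o(1)$. It is important that this $C$ is absolute. Let $\kappa_{j,k}=\gamma(F_{j,k-1})-\gamma(F_{j,k})$. We call $\hat\eta$ \emph{admissible} if $\|\hat\eta\|_2\leq t$ and there is a $\phi$ with $\cE(\phi)\leq1$ such that
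\begin{equation}\label{Eqn:Vert}
D\phi=L\hat\eta+r,\qquad\Delta\phi_k=4\pi\sum_j\left(\kappa_{j,k}+\hat\eta_{j,k-1}-\hat\eta_{j,k}\right)\mu_{j,k}.
\end{equation}
The admissible arrays form a convex set. To see that there is one, complete the compactly supported sequences in the norm $\cE^{1/2}$. By Lemma~\ref{Lem:Cap}, this gives a Hilbert space of sequences in $H^1_{\rm loc}(\C)$, on which the functional $\psi\mapsto\sum\kappa_{j,k}\psi_k[j]$ has norm at most $C_t\sum_jj^{-6}(\log j)^{1/2}=o(1)$. Let $\phi$ be the element of this space such that, for all $\psi$,
\[
\cE(\phi,\psi)=\frac1L\sum_{j,k}r_{j,k}D\psi_{j,k}-\sum_{j,k}\kappa_{j,k}\psi_k[j],
\]
and put $\hat\eta=(D\phi-r)/L$. Summation by parts in $k$ gives~\eqref{Eqn:Vert}. Further, $\cE(\phi)^{1/2}\leq L^{-1/2}\|r\|_2+o(1)\leq1$, and hence
\[
\|\hat\eta\|_2\leq2\|r\|_2/L+o(1)\leq2Ct/L+o(1)\leq t,
\]
because $L$ is large.

We have defined a set-valued map from $\cK$ to itself, whose value is the set of $(\hat q,\hat F,\hat\eta,\hat\epsilon)$ with $\hat\eta$ admissible. We claim that its graph is closed. For fixed $(j,k)$, the series defining $\Phi$ and the sums over columns defining $T$, $\vartheta_k$, $W_k$, and $H_k$ near $q_{j,k}$ converge uniformly on $\cK$. So each entry of $\hat q$, $\hat F$, $\hat\epsilon$, $r$, and $\kappa$ is continuous in the product topology. Along a convergent sequence in the graph, subtract a constant from each $\phi$ so that $\phi_0[\min J]=0$. The bound $\cE(\phi)\leq1$ then gives a subsequence along which every $\phi_k$ converges weakly in $H^1_{\rm loc}$. The circle means converge, so this bound and~\eqref{Eqn:Vert} pass to the limit. This proves the claim.

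The Kakutani--Fan theorem~\cite{Fan} states that a set-valued self-map of a non-empty compact convex subset of a locally convex Hausdorff space has a fixed point if it has closed graph and non-empty convex values. At a fixed point, $\hat\epsilon=\epsilon$ gives $f=F$ and $c=\gamma(F)+\eta$. Together with $\hat F=F$, this gives~\eqref{Eqn:C1}. It also gives $m_{j,k}=\kappa_{j,k}+\eta_{j,k-1}-\eta_{j,k}$. So~\eqref{Eqn:Vert} with $\hat\eta=\eta$, along with $\hat q=q$, yields~\eqref{Eqn:Poisson} and~\eqref{Eqn:C3}. $\Box$

\begin{Lemma}\label{Lem:Emb}
The immersion $X:\Sigma\to\R^3$ just constructed is a proper embedding.
\end{Lemma}

\emph{Proof:} We compare the sheets with the graphs of the functions $\Theta_k=t(gk+\phi_k)$ on $\C$. By~\eqref{Eqn:Grad}, each $\phi_k$ is $C$-Lipschitz. By~\eqref{Eqn:C3}, $|q_{j,k+1}-q_{j,k}|\leq2$ and $|D\phi_{j,k}|\leq C$. So $|\phi_{k+1}-\phi_k|<C$ on all the circles $\partial D(q_{j,k},3)$ and $\partial D(q_{j,k+1},3)$, and off these circles $\phi_{k+1}-\phi_k$ is harmonic. Hence $(|\phi_{k+1}-\phi_k|-C)^+$ is subharmonic on $\C$ with finite Dirichlet integral. Such a function is constant, and here the constant is zero. Thus
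\begin{equation}\label{Eqn:Gap}
\Theta_{k+1}-\Theta_k\geq t(L-C)\quad\text{on }\C .
\end{equation}

Since $\sigma_{j,k}=1+O(t)$, we may replace $\tau_p$ by $\pm|\tau_p|$ in~\eqref{Eqn:Near}. Take the coordinate $\zeta$ at the lower mouth $p$ of a neck, and extend it over the two annuli $|\tau_p|\leq|\zeta|\leq1/4$ and $|\tau_p|\leq|\zeta'|\leq1/4$ by the transition map. On their union, $dX$ then differs from the differential of the catenoid
\begin{equation}\label{Eqn:Cat}
\zeta\mapsto\left(\zeta+|\tau_p|^2/\ol\zeta,\ -2|\tau_p|\log|\zeta/\tau_p|\right)
\end{equation}
by $O(t)$, measured in the metric of the catenoid. We integrate this inward from the circles of radius $1/4$, where we have the estimates of the previous proof. We find that $W_k=z+O(t)$ on all of $\Omega_k$. Likewise, $h_k-\Theta_k=O(t)$ except within $1/4$ of a mouth $p$, where
\[
h_k-\Theta_k=\pm2t\log(1/|z-p|)+O(t),
\]
with the plus sign at lower mouths and the minus sign at upper mouths. With~\eqref{Eqn:Gap}, these estimates show that a bound on $|X|$ bounds both $|z|$ and $|k|$. So $X$ is proper.

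By the \emph{core} of a neck we mean the part of $\Sigma$ within $\sqrt t$ of its two mouths. On the corresponding piece of the catenoid~\eqref{Eqn:Cat}, two points at Euclidean distance $d$ are joined by an arc of a meridian and an arc of a parallel of total length at most $Cd/\sqrt t$. Their images under $X$ are therefore at least $(1-C\sqrt t)d$ apart. So $X$ is injective on each core.

Now suppose that $z\in\Omega_k$ and $\tilde z\in\Omega_l$, with $k\leq l$, have the same image, at height $h$. Then $|z-\tilde z|\leq Ct$, and by~\eqref{Eqn:Gap},
\[
(l-k)\,t(L-C)\leq\left(h-\Theta_k(z)\right)+\left(\Theta_l(\tilde z)-h\right)+Ct .
\]
Each term in parentheses on the right is at most $t(L/2+C)$. The first is at most $t(L/4+C)$ unless $z$ is within $\sqrt t$ of a lower mouth, and the same holds for the second unless $\tilde z$ is within $\sqrt t$ of an upper mouth. If $l>k$, it follows that $l=k+1$ and that both points lie in cores of necks joining these two sheets. The columns are far apart, so this is a single core, and the points coincide in $\Sigma$. If $l=k$ and the points are not in a common core, the segment between them stays at least $\sqrt t/2$ from every mouth. There $dW_k=dz+O(t)$, so $z=\tilde z$. $\Box$

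\section{Harmonic functions on the glued surface}

We can now prove our main theorem.

\begin{THM}
There is a connected, properly embedded minimal surface $M\subset\R^3$, without boundary and with one end, which has bounded Gauss curvature and carries infinitely many linearly independent positive harmonic functions.
\end{THM}

\emph{Proof:} Let $M=X(\Sigma)$. It is properly embedded by Lemma~\ref{Lem:Emb}, and we have seen that $|K|\leq C/t^2$. It has one end, since the distant columns join all the sheets outside any given compact set. Harmonic functions and Dirichlet integrals are conformally invariant, so we may work in the coordinates of the sheets.

Fix $k$. In what follows, constants $C'$ may depend on $t$, $n_0$, and $k$. For $j\in J_n$, let $D_j$ be the closed disk in sheet $k$ with center $P_j$ and radius $\delta_n=\rho_n/N_n$. The open disks with the same centers and twice the radii are disjoint. By~\eqref{Eqn:Pos}, we can choose $n_1\geq n_0$ so that $D(q_{j,k},3)\subset D_j$ for all $j\in J_n$ with $n\geq n_1$, while the remaining disks $D(q_{j,k},3)$ lie in $D(0,\rho_{n_1})$. Then
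\[
\mathcal A=\C\setminus\Big(\ol{D(0,\rho_{n_1})}\cup\bigcup_{n\geq n_1}\bigcup_{j\in J_n}D_j\Big)
\]
is a connected open set whose closure lies in the interior of $\Omega_k$. For $n\geq n_1$, let $\nu_n$ be arc length on $\bigcup_{j\in J_n}\partial D_j$, normalized to have mass one.

We first bound the Green's function. Let $\psi$ be a compactly supported Lipschitz function on $M$. Restrict it to each $\Omega_l$, and extend it harmonically over the removed disks to get a sequence $(\psi_l)$. The energy of the extension in $D(p,|\tau_p|)$ is at most $C$ times the energy of $\psi$ in the annulus $|\tau_p|<|z-p|<2|\tau_p|$. The means of $\psi$ at the two mouths of a neck agree, so~\eqref{Eqn:Log} bounds $(D\psi_{j,l})^2$ by $C_t$ times the energy in $D(q_{j,l},3)$ and $D(q_{j,l+1},3)$. Hence $\cE((\psi_l))\leq C_t\int_M|\nabla\psi|^2$. Applying~\eqref{Eqn:Log} in each $D_j$, and then the Cauchy--Schwarz inequality, we see that $\int\psi\,d\nu_n$ differs from $N_n^{-1}\sum_{j\in J_n}\psi_k[j]$ by at most $CnN_n^{-1/2}\cE((\psi_l))^{1/2}$. So Lemma~\ref{Lem:Cap} gives
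\begin{equation}\label{Eqn:Cap}
\Big|\int\psi\,d\nu_n\Big|\leq C'2^{-n^2/5}\Big(\int_M|\nabla\psi|^2\Big)^{1/2}.
\end{equation}
In particular, the support of $\nu_n$ has positive capacity. So $M$ has a minimal positive Green's function $\cG$, normalized by $-\Delta\cG(o,\cdot)=\delta_o$. Fix $o\in\mathcal A$, and let $T_0$ be the maximum of $\cG(o,\cdot)$ outside a small disk about $o$ contained in $\mathcal A$. If $\cG'$ is the Green's function with pole $o$ of a smooth, relatively compact domain, then $\min(\cG',T_0)$ has Dirichlet integral $T_0$. Applying~\eqref{Eqn:Cap} to these functions and exhausting $M$, we get
\begin{equation}\label{Eqn:Green}
\int\cG(o,\cdot)\,d\nu_n\leq C'2^{-n^2/5}.
\end{equation}

Next, let $V$ be a positive harmonic function on $\mathcal A$ which vanishes continuously on $\partial\mathcal A$. One obtains $V$ as a limit of Green's functions of $\mathcal A$, normalized at $o$, whose poles tend to infinity. (The limit vanishes on each boundary circle by Harnack's inequality and a barrier in a collar of that circle.) Extended by zero, $V$ is subharmonic both on $\C$ and on $M$. It is unbounded, being non-constant and subharmonic on $\C$.

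We claim that its Riesz measure $\Delta V$ satisfies
\begin{equation}\label{Eqn:Riesz}
\Delta V\leq C'C^n\,n!\;\nu_n\quad\text{on }\bigcup_{j\in J_n}\partial D_j,\qquad n\geq n_1 .
\end{equation}
Let $v_n$ be the mean of $V$ over $\partial D(0,4\rho_n)$. The region where $2\rho_n<|z|<48\rho_n$ and $|z-10\rho_n|>3\rho_n/2$ lies in $\mathcal A$ and, up to scale, does not depend on $n$. So Harnack's inequality gives $V\leq Cv_n$ on both $\partial D(0,24\rho_n)$ and $\partial D(10\rho_n,2\rho_n)$. For $12\rho_n\leq s\leq8\rho_{n+1}$, the mean of $V$ over $\partial D(0,s)$ is a non-negative affine function of $\log s$, and its slope is therefore at most $Cv_n$. Since $\log(\rho_{n+1}/\rho_n)\leq Cn$, we get $v_{n+1}\leq Cnv_n$. Thus $v_n\leq C'C^nn!$.

Now let $\chi$ be the harmonic function on $D(10\rho_n,2\rho_n)\setminus\bigcup_{j\in J_n}D_j$ which equals $1$ on the outer circle and $0$ on the others. Then $V\leq Cv_n\chi$ on this domain. The disks $D_j$ lie in $D(10\rho_n,3\rho_n/2)$, so the total flux of $\chi$ is at most $2\pi/\log(4/3)$, by monotonicity of capacity. By rotational symmetry, the flux through each $\partial D_j$ is at most $C/N_n$. Hence the mean of $\chi$ over $\partial D(P_j,3\delta_n/2)$ is at most $C/N_n$, and by Harnack's inequality so is its maximum there. A logarithmic barrier then bounds the normal derivative of $\chi$ on $\partial D_j$ by $C/(N_n\delta_n)$. This proves~\eqref{Eqn:Riesz}.

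The rest of $\Delta V$ is a finite measure on $\partial D(0,\rho_{n_1})$. By~\eqref{Eqn:Green} and~\eqref{Eqn:Riesz}, the Green potential $\Pi$ of the measure $\Delta V$ on $M$ satisfies
\[
\Pi(o)\leq C'+C'\sum_{n\geq n_1}C^n\,n!\,2^{-n^2/5}<\infty .
\]
So $\Pi$ is a positive superharmonic function with $\Delta\Pi=-\Delta V$. Therefore $U=V+\Pi$ is positive and harmonic on $M$, and it is unbounded because $U\geq V$.

We have produced such functions $V_k$, $\Pi_k$, and $U_k$ for every $k\in\Z$. Suppose that a finite linear combination $\sum\xi_kU_k$ vanishes. The $V_k$ have disjoint supports, so
\[
\sum|\xi_k|V_k=\Big|\sum\xi_kV_k\Big|\leq\sum|\xi_k|\Pi_k .
\]
A subharmonic function lying below a Green potential is non-positive. Thus every $\xi_k$ is zero, and the $U_k$ are linearly independent. $\Box$

Neel's theorem~\cite{Neel} says that every bounded harmonic function on a connected, properly embedded minimal surface of bounded curvature in $\R^3$ is constant. It applies to $M$, so the two Liouville properties differ on this class of surfaces.

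\begin{Cor}
There is a complete, embedded minimal surface of bounded curvature in $\R^3$ which has the weak Liouville property but not the strong Liouville property.
\end{Cor}

We close by noting that known results force any such example to have large, nearly flat regions. Let $M$ be any connected, properly embedded minimal surface of bounded curvature. Because of its tubular neighborhood~\cite{MR}, every sequence of translates $M-p_n$ with $p_n\in M$ has a subsequence converging smoothly, with multiplicity one, to a properly embedded minimal surface. Suppose that no such limit contains a plane. By the strong halfspace theorem~\cite{HM}, each limit is then connected and lies in no halfspace. The first property shows that points of $M$ at bounded distance in $\R^3$ are at bounded distance in $M$. The second bounds the radii of balls disjoint from $M$. So $M$ is roughly isometric to $\R^3$. Kanai~\cite{Kanai} proves that a complete manifold of bounded geometry and dimension at most $d$ which is roughly isometric to $\R^d$ has the strong Liouville property, and this applies to $M$.

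\end{document}
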